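\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PO}{\mathbb{P}_{\mathcal{O}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Om}{\Omega}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Rotating Navier--Stokes flow outside an obstacle]{Global regularity and sharp decay estimates for the rotating Navier--Stokes equations in exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional rotating Navier--Stokes equations outside an arbitrary smooth obstacle, with the no-slip condition and any non-zero rotation speed. We prove that the Stokes--Coriolis semigroup satisfies the same sharp $L^1$--$L^p$ dispersive estimates as in the whole space. We show that small enstrophy implies global regularity, with no restriction on the size of the energy. Every Leray solution with integrable datum obeys the dispersive decay rates, and its asymptotic profile is given by the Fourier transform in time of the force on the obstacle. For $2\le p<4$ the rate is attained if and only if this force does not vanish identically in time. This yields an explicit generic condition on the initial datum, valid at any amplitude, under which the decay rate is exact.
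\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $K\subset\R^3$ be the closure of a non-empty bounded open set with smooth boundary, and assume that $\OO=\R^3\setminus K$ is connected. The subject of this paper is the problem
\begin{equation}\label{NS}
\begin{cases}
\partial_tu-\Delta u+\Om e_3\times u+(u\cdot\nabla)u+\nabla P=0,\quad \div u=0, & t>0,\ x\in\OO,\\
u=0, & t>0,\ x\in\partial\OO,\\
u(0,x)=u_0(x), & x\in\OO.
\end{cases}
\end{equation}
It describes a fluid that rotates together with the rigid obstacle $K$, seen from the rotating frame. Here $u$ is the deviation from rigid rotation and $P$ is the reduced pressure. The number $\Om\neq0$ is arbitrary and fixed. No convexity, symmetry or non-trapping condition is imposed on $K$.

Global regularity under fast rotation goes back to Babin--Mahalov--Nicolaenko \cite{BMN} on the torus and to Chemin--Desjardins--Gallagher--Grenier \cite{CDGG} in $\R^3$. In $\R^3$ the linear flow is an explicit Fourier multiplier \cite{HS} with the phase $\Psi(\xi)=\xi_3/|\xi|$. Using its dispersion, Iwabuchi--Takada \cite{IT} and Koh--Lee--Takada \cite{KLT} obtained global solutions under the condition
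\begin{equation}\label{ITcond}
\n{u_0}_{\dot H^\sigma}\le c|\Om|^{\frac12(\sigma-\frac12)},\qquad \tfrac12<\sigma<\tfrac9{10}.
\end{equation}
The decay of such solutions was studied in \cite{ET,Yo}; see also \cite{Kim} for rotating MHD flows with data in the inhomogeneous spaces $H^\sigma$, $\frac12<\sigma<\frac32$. The sharp rates were found by Fujii--Li--Xu \cite{FLX}. Put $\jb{\tau}=1+|\tau|$ and
\[
\DD_p(\tau)=\begin{cases}
\jb{\tau}^{-\frac32(1-\frac2p)} & (2\le p<4),\\
\jb{\tau}^{-\frac34}(\log(e+|\tau|))^{\frac14} & (p=4),\\
\jb{\tau}^{-(1-\frac1p)} & (4<p\le\infty),
\end{cases}
\qquad r_p(t)=t^{-\frac32(1-\frac1p)}\DD_p(t).
\]
They showed that the linear flow maps $L^1(\R^3)$ to $L^p(\R^3)$ with norm $O(r_p(t))$. In particular the $L^\infty$ rate is $t^{-5/2}$. For fast rotation they proved that nonlinear solutions with integrable data are $o(r_p(t))$, and $O(t^{-1/2}r_p(t))$ under a moment condition. They obtained a matching lower bound for a particular small datum.

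These results rely on the Fourier transform. In exterior domains, decay estimates are known for the Stokes semigroup \cite{Iw} and for a body spinning in a fluid at rest at infinity \cite{HiS}, but neither problem has inertial waves. To our knowledge it was not known whether the dispersive rates survive when these waves are scattered by a no-slip obstacle. \emph{We show that they do, and that the force on the obstacle decides whether they are attained.}

Let $H$ and $V$ be the closures of $C^\infty_{c,\rm sol}(\OO)$, the solenoidal test fields, in $L^2$ and $H^1$. Fields on $\OO$ are always extended by zero. Let $\PO$ be the orthogonal projection onto $H$, and set
\[
A=-\PO\Delta,\qquad L=A+\Om\,\PO(e_3\times\cdot),\qquad S(t)=e^{-tL}.
\]
Unless otherwise stated, constants may depend on $K$, $\Om$ and the exponents.

\begin{thm}\label{T1}
Let $2\le p\le\infty$ and $m\in\mathbb N\cup\{0\}$. For all $f\in L^1(\OO)\cap L^2(\OO)$ and $t\ge1$,
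\begin{align}
\n{\nabla^mS(t)\PO f}_{L^p(\OO)}&\le C\big(t^{-\frac m2}r_p(t)+t^{-\frac52}\big)\n{f}_{L^1},\label{lin}\\
\n{S(t)\PO f}_{L^{4,\infty}(\OO)}&\le Ct^{-\frac{15}8}\n{f}_{L^1}.\label{linw}
\end{align}
\end{thm}

The second result concerns global regularity. For $1\le\sigma<\frac32$ let
\[
\n{u}_{X^\sigma}=\n{\min\{|\xi|,|\xi|^\sigma\}\,\widehat u}_{L^2(\R^3)}.
\]
Up to a normalizing constant, this norm is at most $\n{u}_{\dot H^\sigma}$ and at most $\n{\nabla u}_{L^2}$, and $X^1$ is the enstrophy norm.

\begin{thm}\label{T2}
Let $1\le\sigma<\frac32$. There is $\varepsilon>0$ such that for every $u_0\in V$ with $\n{u_0}_{X^\sigma}\le\varepsilon$ the strong solution of \eqref{NS} is global, and
\[
\sup_{t\ge0}\n{u(t)}_{X^\sigma}+\n{u}_{L^2(0,\infty;L^\infty)}\le C\n{u_0}_{X^\sigma}.
\]
Neither $\varepsilon$ nor $C$ depends on $\n{u_0}_{L^2}$. Moreover, every Leray solution with $u_0\in H$ is smooth for $t>C\n{u_0}_{L^2}^2$.
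\end{thm}

\begin{rem}
(i) The smallness condition is supercritical. Let $U\in C^\infty_{c,\rm sol}(\R^3\setminus\{0\})$ be non-zero and let $0<a<1$. Taking $\sigma$ close to $\frac32$, we see that $u_0=\lambda^aU(\lambda x)$ is admissible for small $\lambda$, although its critical norms grow like $\lambda^{a-1}$. Without rotation, the analogous statement in $\R^3$ would imply global regularity for all data by scaling.

(ii) The proof also applies to $K=\emptyset$. By scaling it extends \eqref{ITcond} to $1\le\sigma<\frac32$ for finite-energy data. For $\sigma\ge\frac32$ the norm $X^\sigma$ no longer controls the velocity locally.

(iii) For $K\ne\emptyset$ the constant $\varepsilon$ depends on $\Om$. We do not settle whether a fixed large datum outside a fixed obstacle gives a global strong solution as $|\Om|\to\infty$. The next two theorems do not need this, since they apply to weak solutions.
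\end{rem}

Let $u$ be a Leray solution (see Section \ref{S21}). Choose $\Lambda_j\in C^\infty_{c,\rm sol}(\R^3)$ equal to $e_j$ near $K$, and define the \emph{impulse} $I=(I_1,I_2,I_3)$ by
\begin{equation}\label{imp}
I_j(t)=(u(t)-u_0,\Lambda_j)+\int_0^t\big[(\nabla u,\nabla\Lambda_j)+(\Om e_3\times u+(u\cdot\nabla)u,\Lambda_j)\big]ds.
\end{equation}
This continuous function does not depend on the choice of $\Lambda_j$. Where $u$ is smooth,
\[
\frac{dI}{dt}=\int_{\partial\OO}(\partial_nu-Pn)\,dS,
\]
with $n$ the outer normal of $\OO$. Thus $dI/dt$ is the net force exerted by the obstacle on the fluid. We also need the orthogonal projections
\[
Q_\pm(\xi)=\frac12\Big(\mathrm{Id}-\frac{\xi\otimes\xi}{|\xi|^2}\pm i\frac{\xi}{|\xi|}\times\Big).
\]

\begin{thm}\label{T3}
Let $u$ be any Leray solution with $u_0\in H\cap L^1(\OO)$. For all large $t$,
\begin{equation}\label{up}
\n{u(t)}_{L^p}\le Cr_p(t)\quad(2\le p\le\infty),\qquad \n{u(t)}_{L^{4,\infty}}\le Ct^{-\frac{15}8},
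\end{equation}
where $C$ may depend on $u$. The limit $I_\infty=\lim_{t\to\infty}I(t)$ exists, and $I-I_\infty$ is integrable. Define
\begin{gather*}
M(\lambda)=\int_0^\infty e^{-i\lambda t}dI(t):=I_\infty+i\lambda\int_0^\infty e^{-i\lambda t}(I(t)-I_\infty)\,dt,\\
\widehat{\UU}(t,\xi)=e^{-t|\xi|^2}\sum_\pm e^{\pm i\Om t\Psi(\xi)}Q_\pm(\xi)M(\pm\Om\Psi(\xi)).
\end{gather*}
Then $M\in C^1(\R)$, and for $2\le p<\infty$,
\begin{equation}\label{prof}
\n{u(t)-\UU(t)}_{L^p(\R^3)}=o(r_p(t))\qquad(t\to\infty).
\end{equation}
\end{thm}

We turn to sharpness. Let $\phi_j$ be the Kirchhoff potentials, defined by $\Delta\phi_j=0$ in $\OO$, $\partial_n\phi_j=n_j$ on $\partial\OO$ and $\nabla\phi_j\in L^2$.

\begin{thm}\label{T4}
Let $u$ be as in Theorem \ref{T3}. The lower bounds below hold with some $c>0$ for all large $t$.
\begin{enumerate}
\item If $I\not\equiv0$, then $\n{u(t)}_{L^p}\ge cr_p(t)$ for $2\le p<4$, and $\n{u(t)}_{L^{4,\infty}}\ge ct^{-15/8}$. If $I\equiv0$, then $\n{u(t)}_{L^p}=o(r_p(t))$ for $2\le p<\infty$.
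\item If $u_0\in C^\infty_{c,\rm sol}(\OO)$ and
\begin{equation}\label{crit}
\int_\OO\big(\Om e_3\times u_0+(u_0\cdot\nabla)u_0\big)\cdot\nabla\phi_j\,dx\neq0\quad\text{for some }j,
\end{equation}
then $I\not\equiv0$. Condition \eqref{crit} holds on an open dense subset of $C^\infty_{c,\rm sol}(\OO)$.
\item If $I_\infty\neq0$, then $\n{u(t)}_{L^p}\ge cr_p(t)$ for all $2\le p\le\infty$. For every $K$ there are $u_0\in C^\infty_{c,\rm sol}(\OO)$ with $I_\infty\ne0$.
\end{enumerate}
\end{thm}

\begin{rem}
(i) By (2), a single integral of a datum of any size can certify the exact decay rate of all its Leray solutions, whatever singularities they may develop. The gain of $t^{-1/2}$ found in \cite{FLX} is generically destroyed by the obstacle.

(ii) For $\Om=0$, the link between the net force and fast decay is due to Kozono \cite{Ko}, and expansions with lower bounds are due to He--Miyakawa \cite{HM}. Setting $\Om=0$ in $\UU$ leaves only the vector $M(0)=I_\infty$. For $\Om\neq0$ the profile sees $M$ on an interval, and hence determines the force at all times.

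(iii) The case $I\equiv0$ occurs, for instance, for the solutions in Theorem \ref{T2} when $K=-K$ and $u_0$ is odd.

(iv) The proofs of Theorem \ref{T3} and of Theorem \ref{T4}(1),(3) apply to $S(t)u_0$ once the quadratic term is deleted. Hence \eqref{lin} with $m=0$ and \eqref{linw} are optimal.
\end{rem}

Let us describe the method. The classical route to decay in exterior domains is a local energy decay estimate followed by a cut-off argument \cite{Iw,HiS}. The local estimate is usually derived from expansions of the resolvent at isolated points of the imaginary axis. Here, already in $\R^3$, the spectrum contains the whole segment $i[-|\Om|,|\Om|]$. We work instead with the identity
\[
tS(t)=\int_0^tS(t-s)S(s)\,ds,
\]
in the spirit of the identities for cut-off resolvents used in scattering theory \cite{Vo}. Each factor on the right is a whole-space flow driven by a source near $K$. So $tS(t)$ is locally the convolution of two such sources with $t$ times the whole-space kernel, and this product is $O(t^{-3/2})$ thanks to dispersion. Starting from the energy inequality, three applications of the identity give local decay at the rate $t^{-5/2}$. For Theorem \ref{T2} we combine a whole-space Strichartz estimate with a local energy bound, as Smith--Sogge \cite{SS} did for the wave equation. Viscosity supplies the local bound for every obstacle.

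Section \ref{sec:pre} contains standard facts and a representation formula. Section \ref{sec:lin} proves the linear estimates and the lower bounds for the profile. Section \ref{sec:non} proves Theorems \ref{T2}, \ref{T3} and \ref{T4}.

\section{Preliminaries}\label{sec:pre}
We write $\n{\cdot}_p$ for the $L^p$ norm, $\OO_R=\OO\cap B_R$ and $\LL=-\Delta+\Om e_3\times$. The radius $R$ always satisfies $K\subset B_{R-1}$. A prime on an operator means that $\Om$ is replaced by $-\Om$. Thus $S'(t)$ is the adjoint of $S(t)$.

\subsection{The Stokes--Coriolis operator and classes of solutions}\label{S21}
We use the following facts from \cite{He,So}. They are unaffected by the Coriolis term, which is bounded and skew-adjoint on $H$.

The domain of $A$ is $V\cap H^2(\OO)$, and
\begin{equation}\label{Hey}
\n{\nabla^2w}_{L^2(\OO)}\le C(\n{Aw}_2+\n{\nabla w}_2).
\end{equation}
The semigroup $S(t)$ is analytic and contractive, and $2\int_0^\infty\n{\nabla S(t)f}_2^2dt\le\n{f}_2^2$. For $0<t\le2$,
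\begin{equation}\label{short}
\n{S(t)f}_{H^1}\le Ct^{-\frac12}\n{f}_2,\qquad \n{S(t)f}_\infty\le Ct^{-\frac34}\n{f}_2.
\end{equation}
For $u_0\in V$, problem \eqref{NS} has a unique maximal \emph{strong solution}
\[
u\in C([0,T^*);V)\cap L^2_{\rm loc}([0,T^*);H^2).
\]
It is smooth and continuous in $H^2$ for $t>0$, and $T^*=\infty$ if $\n{u(t)}_{H^1}$ stays bounded. If $u_0\in D(A)$, then $u\in C^1([0,T^*);H)$.

A \emph{Leray solution} is a weak solution $u\in C_w([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);V)$ such that
\begin{equation}\label{SEI}
\n{u(t)}_2^2+2\int_s^t\n{\nabla u}_2^2\,d\tau\le\n{u(s)}_2^2\qquad(t\ge s)
\end{equation}
for $s=0$ and almost every $s>0$. If \eqref{SEI} holds at $s$ and $u(s)\in V$, we call $s$ a \emph{good time}. After a good time, $u$ agrees with the strong solution issued from $u(s)$ for as long as the latter exists. Leray solutions are constructed for every $u_0\in H$ as in \cite{MS}. The only new term there is the part of the pressure due to the Coriolis force. It is bounded in $L^2(0,T;L^6)$, so its flux at infinity is removed by cut-off functions whose gradients are small in $L^3$.

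\begin{lemm}\label{ell}
Let $u(t)=S(t)\PO f$. For $t>0$ and $j,m\ge0$,
\[
\n{\partial_t^ju(t)}_{H^{2m}(\OO_R)}\le C\sum_{i\le j+m}\n{\partial_t^iu(t)}_{L^2(\OO_{R+1})}.
\]
\end{lemm}
\begin{proof}
Suppose that $-\Delta v+\nabla q=h$ and $\div v=0$ in $\OO$, with $v=0$ on $\partial\OO$. Caccioppoli's inequality and local Stokes regularity \cite{GM}, \cite[Chapter IV]{Ga} give, for $R<R_1$,
\[
\n{v}_{H^{k+2}(\OO_R)}\le C\big(\n{h}_{H^k(\OO_{R_1})}+\n{v}_{L^2(\OO_{R_1})}\big).
\]
Apply this repeatedly with $v=\partial_t^iu$ and $h=-\partial_t^{i+1}u-\Om e_3\times\partial_t^iu$.
\end{proof}

\subsection{The whole-space kernel}
Let $\PP$ be the Helmholtz projection on $\R^3$, and put
\[
W(\tau)=\sum_\pm e^{\pm i\Om\tau\Psi(D)}Q_\pm(D),\qquad T(t)=e^{t\Delta}W(t).
\]
Then $T(0)=\PP$, and $T(t)f$ is the linear flow in $\R^3$ with datum $\PP f$. We write $\dot T=dT/dt$ and denote the kernel of $e^{t\Delta}W(\tau)$ by $\Gamma(t,\tau)$. The next lemma is \cite[Proposition 3.6]{FLX}, applied to $\mathscr F^{-1}[\Psi^jQ_\pm]\in\dot B^0_{1,\infty}$.

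\begin{lemm}[\cite{FLX}]\label{ker}
For $2\le p\le\infty$, $j,m\ge0$, $t>0$ and $\tau\in\R$,
\[
\n{\nabla^m\partial_\tau^j\Gamma(t,\tau)}_p\le Ct^{-\frac32(1-\frac1p)-\frac m2}\DD_p(\tau).
\]
The estimate for $p=4$ holds in $L^{4,\infty}$ without the logarithm.
\end{lemm}

Let $Y^k$ be the dual of $H^k(B_R)$. Its elements are distributions $\sum_{|\alpha|\le k}\partial^\alpha h_\alpha$ with $h_\alpha\in L^2(\R^3)$ supported in $\overline{B_R}$.

\begin{lemm}\label{off}
For $2\le p\le\infty$ and $j,m\ge0$,
\begin{align}
\n{\nabla^m\partial_t^jT(t)h}_p&\le Ct^{-\frac m2}r_p(t)\n{h}_{L^1+Y^2}&&(t\ge1),\label{off1}\\
\n{\nabla^m\partial_t^jT(t)h}_{L^p(|x|>R+1)}&\le C\jb{t}^{-\frac m2}r_p(1+t)\n{h}_{Y^2}&&(t\ge0).\label{off2}
\end{align}
The estimates for $p=4$ hold in $L^{4,\infty}$ without the logarithm.
\end{lemm}
\begin{proof}
For $t\ge1$, use Lemma \ref{ker} and Young's inequality. For $0\le t\le1$, the symbol $\mathsf m$ of $\nabla^m\partial_t^jT(t)$ satisfies $|\partial^\alpha\mathsf m(\xi)|\le C_\alpha|\xi|^{-|\alpha|}(1+|\xi|)^{m+2j}$ uniformly in $t$. A dyadic decomposition shows that its kernel is $O(|x|^{-3})$ for $|x|\ge1$. This holds for every $m$, and \eqref{off2} follows.
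\end{proof}

\subsection{A representation formula}
Let $\chi\in C_c^\infty(B_{R-1/3})$ equal $1$ on $B_{R-2/3}$. Let $\mathbb B$ be the Bogovski\u{\i} operator on the annulus $\{R-1<|x|<R\}$ \cite[Section III.3]{Ga}. We extend it to functions of non-zero mean by first subtracting a multiple of a fixed bump function. Define
\[
\Pi\varphi=\chi\varphi-\mathbb B(\nabla\chi\cdot\varphi),\qquad J\varphi=\varphi-\Pi\varphi.
\]
The operator $\Pi$ is bounded from $H^k(B_R)$ to $H^k_0(B_R)$ for all $k\ge0$. It is bounded on $L^\infty$, and its adjoint $\Pi^*$ is bounded on $L^1$. We have $\Pi\varphi=\varphi$ near $K$. If $\varphi$ is solenoidal, so are $\Pi\varphi$ and $J\varphi$. Hence $J$ maps solenoidal fields in $L^2(\R^3)$, $H^1(\R^3)$ and $H^2(\R^3)$ into $H$, $V$ and $D(A)$ respectively.

For $u\in V$ define $b=\Pi^*u$ and $c=\Pi^*\LL u$, that is,
\[
\langle b,\varphi\rangle=(u,\Pi\varphi),\qquad\langle c,\varphi\rangle=(u,\LL'\Pi\varphi)=(\nabla u,\nabla\Pi\varphi)+\Om(e_3\times u,\Pi\varphi).
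\]
Then
\begin{equation}\label{bc}
\n{b}_{Y^0}+\n{c}_{Y^2}\le C\n{u}_{L^2(\OO_R)},\qquad\n{c}_{Y^1}\le C\n{u}_{H^1(\OO_R)}.
\end{equation}

\begin{lemm}\label{rep}
Let $u$ be either $S(t)\PO f$ with $f\in L^2$ and $g=0$, or a Leray solution with $f=u_0$ and $g=-(u\cdot\nabla)u$. Put $a=J^*f$. Then, in the sense of distributions on $\R^3$,
\begin{equation}\label{repf}
u(t)=T(t)a+\PP b(t)+\int_0^t\big[\dot T(t-s)b(s)+T(t-s)\big(c(s)+J^*g(s)\big)\big]ds.
\end{equation}
\end{lemm}
\begin{proof}
Let $\phi\in C_c^\infty(\R^3)$ and $\varphi(s)=T'(t-s)\phi$. Testing the equation with $J\varphi$ gives
\[
(u(t),J\PP\phi)-(f,JT'(t)\phi)=\int_0^t\big[(u,\partial_sJ\varphi-\LL'J\varphi)+(g,J\varphi)\big]ds.
\]
The field $\partial_s\varphi-\LL'\varphi$ is a gradient in $L^2(\R^3)$, so it is orthogonal to $u$. The first term of the integrand is therefore $\langle c,\varphi\rangle-\langle b,\partial_s\varphi\rangle$. Since $(u(t),J\PP\phi)=(u(t),\phi)-\langle b(t),\PP\phi\rangle$, this is \eqref{repf}.
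\end{proof}

\section{Linear analysis}\label{sec:lin}
\subsection{Local energy decay}
\begin{prop}\label{LED}
For every $R$, $j$ and $m$, and every $f\in L^2(\OO)$ supported in $\overline{B_R}$,
\[
\n{\partial_t^jS(t)\PO f}_{H^m(\OO_R)}\le Ct^{-\frac52}\n{f}_2\qquad(t\ge1).
\]
\end{prop}
\begin{proof}
Let $f$ and $f'$ be unit vectors in $L^2(\OO_R)$. Put $u=S(\cdot)\PO f$ and $u'=S'(\cdot)\PO f'$. Let $a,b,c$ and $a',b',c'$ be the sources from Lemma \ref{rep}. They all take values in $Y^1$.

\smallskip\noindent{\it Step 1. A convolution identity.}
Denote the Laplace transform in time, at real $z>0$, by a tilde. By \eqref{repf},
\[
\widetilde u(z)=\widetilde T(z)\big(a+z\widetilde b(z)+\widetilde c(z)\big),
\]
and the same holds for $u'$. We have $(\widetilde u,\widetilde u')=((z+L)^{-2}\PO f,f')$, which is the transform of $t\,(u(t),f')$. Likewise, $\widetilde T(z)^2$ is the transform of $\Theta(\tau)=\tau T(\tau)\mathbf 1_{\tau>0}$.

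Define the $Y^1$-valued measures $\mu_0=a\delta_0+c(s)ds$ and $\mu_1=b(s)ds$ on $[0,\infty)$, and similarly $\mu_0',\mu_1'$. Set
\[
\Phi_{ik}(t)=\iint\big\langle\Theta(t-s-s')\mu_i(ds),\mu'_k(ds')\big\rangle.
\]
Uniqueness of the Laplace transform gives
\begin{equation}\label{conv}
t\,(u(t),f')=\Phi_{00}+\partial_t(\Phi_{01}+\Phi_{10})+\partial_t^2\Phi_{11}.
\end{equation}

\smallskip\noindent{\it Step 2. Bounds for the convolutions.}
For $\tau\le2$, the operator $\Theta(\tau)$ is uniformly bounded from $H^{-1}(\R^3)$ to $H^1(\R^3)$. For $\tau\ge1$, estimate \eqref{off1} with $p=\infty$ gives
\[
|\langle\partial_\tau^n\Theta(\tau)h,h'\rangle|\le C_n\tau^{-\frac32}\n{h}_{Y^1}\n{h'}_{Y^1}.
\]
By a smooth cut-off, split each of $\mu_i$, $\Theta$ and $\mu_k'$ into a part supported in $[0,2]$ and a part supported in $[1,\infty)$. The second parts are smooth in time. For $t>6$, the term containing the three first parts vanishes. In every other term, we let all time derivatives fall on one of the second parts.

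Using \eqref{short}, \eqref{bc} and \eqref{conv}, we obtain for $t>6$
\begin{equation}\label{boot}
\big|\partial_t^j[t\,(u(t),f')]\big|\le C_j\big(\nu*\jb{\cdot}^{-\frac32}*\nu'\big)(t).
\end{equation}
Here the convolutions are taken on $[0,\infty)$,
\[
\nu=\delta_0+\big(s^{-\frac12}\mathbf 1_{s<2}+N(s)\mathbf 1_{s>1}\big)ds,\qquad N(s)=\sum_{i\le j+2}\n{\partial_s^iu(s)}_{H^1(\OO_R)},
\]
and $\nu'$, $N'$ are defined in the same way from $u'$.

\smallskip\noindent{\it Step 3. Bootstrap.}
Suppose that, for every $R$ and $j$ and both signs of $\Om$, the right side of \eqref{boot} is $O(\kappa(t))$ uniformly in $f$ and $f'$. Here $\kappa$ will be $1$, $t^{-1}\log t$ or $t^{-3/2}$. Since $t\partial_t^jy=\partial_t^j(ty)-j\partial_t^{j-1}y$, induction on $j$ gives $\n{\partial_t^ju(t)}_{L^2(\OO_R)}=O(\kappa(t)/t)$. By Lemma \ref{ell}, the same bound holds in every $H^m(\OO_R)$. In particular it holds for $N$ and $N'$. Bounded times are covered by analyticity.

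To start, note that $\partial_s^iu(s)=S(s-1)\partial_s^iu(1)$ and $\n{\partial_s^iu(1)}_2\le C_i$. The energy and Sobolev inequalities then bound $N$ and $N'$ in $L^2(1,\infty)$. As $\jb{\cdot}^{-3/2}\in L^1\cap L^\infty$, we may take $\kappa=1$. Hence $N,N'=O(t^{-1})$.

Inserting this in \eqref{boot}, we may take $\kappa=t^{-1}\log t$. Hence $N,N'=O(t^{-3/2})$. Inserting this in turn, we may take $\kappa=t^{-3/2}$, which is the assertion.
\end{proof}

\subsection{Decay estimates}
\begin{proof}[Proof of Theorem \ref{T1}]
{\it Step 1. Localized data.}
Let $f\in L^2(\OO_R)$ and $u=S(\cdot)\PO f$. We claim that
\begin{equation}\label{locinf}
\n{\partial_t^ju(t)}_\infty\le Ct^{-\frac52}\n{f}_2\qquad(t\ge1).
\end{equation}
On $\OO_{R+1}$ this follows from Proposition \ref{LED}. On $\{|x|>R+1\}$, differentiate \eqref{repf} $j$ times in $t$. We obtain three kinds of terms:
\begin{itemize}
\item the term $\partial_t^jT(t)a$;
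\item derivatives of $T$ at time $0$, applied to time derivatives of $b(t)$ and $c(t)$;
\item the integral, with all the derivatives falling on $T$.
\end{itemize}
Each is $O(t^{-5/2})\n{f}_2$ by \eqref{off2}, \eqref{bc} and Proposition \ref{LED}. For the integral we use $\jb{\cdot}^{-5/2}*\jb{\cdot}^{-5/2}\le C\jb{\cdot}^{-5/2}$.

\smallskip\noindent{\it Step 2. Integrable data.}
Now let $f\in L^1\cap L^2$ and $u=S(\cdot)\PO f$. Apply \eqref{locinf} and \eqref{short} to $S'$ and argue by duality. For every $R$ this gives
\[
\n{\partial_t^ju(t)}_{L^2(\OO_R)}\le Ct^{-\frac52}\n{f}_1\quad(t\ge1),\qquad\n{u(t)}_2\le Ct^{-\frac34}\n{f}_1\quad(t\le1).
\]
By Lemma \ref{ell}, estimate \eqref{lin} holds on $\OO_{R+1}$.

Put $\omega(t)=\jb{t}^{-m/2}r_p(1+t)+\jb{t}^{-5/2}$. Since $\n{a}_1\le C\n{f}_1$, formula \eqref{repf} and Lemma \ref{off} give, for $t\ge1$,
\[
\n{\nabla^mu(t)}_{L^p(|x|>R+1)}\le C\Big(\omega(t)+\int_0^t\omega(t-s)s^{-\frac34}\jb{s}^{-\frac74}ds\Big)\n{f}_1.
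\]
The integral over $s\le t/2$ is $O(\omega(t))$. The function $\jb{t}^{5/2}\omega(t)$ is comparable to a non-decreasing function, so $t^{-5/2}\omega(t-s)\le C\omega(t)\jb{t-s}^{-5/2}$. Hence the integral over $s\ge t/2$ is also $O(\omega(t))$. This proves \eqref{lin}. The same argument proves \eqref{linw}.
\end{proof}

From now on $R$ is fixed, and $S(t)\PO$ is extended to $L^1$ by continuity. The $L^1$--$L^2$ bound above holds for all $t>0$. With duality and interpolation we get, for $2\le p\le\infty$,
\begin{equation}\label{heat}
\n{S(t)\PO}_{L^1\to L^2}\le Ct^{-\frac34},\qquad\n{S(t)\PO}_{L^2\to L^p}\le Ct^{-\frac32(\frac12-\frac1p)}\qquad(t>0).
\end{equation}

\subsection{Space-time estimates}
Fix $1\le\sigma<\frac32$ and write $X=X^\sigma$. Since $2\sigma<3$, the Cauchy--Schwarz inequality gives $\int_{|\xi|\le1}|\widehat\varphi|\,d\xi\le C\n{\varphi}_X$. Hence
\begin{equation}\label{emb}
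\n{\varphi}_{H^1(B_R)}\le C\n{\varphi}_X\qquad(\varphi\in H^1(\R^3)).
\end{equation}

\begin{prop}\label{ST}
Let $u_0\in V$ and $F\in L^2(0,t_*;H^1_0(\OO))$. Let $u$ solve $\partial_tu+Lu=\PO\div F$ with $u(0)=u_0$. Then, with norms over $(0,t_*)$ and $C$ independent of $t_*$,
\[
\n{u}_{L^\infty X}+\n{u}_{L^2L^\infty}\le C\delta,\qquad\delta:=\n{u_0}_X+\n{F}_{L^2X}.
\]
\end{prop}
\begin{proof}
{\it Step 1. The whole space.}
Let $v(t)=T(t)u_0+\int_0^tT(t-s)\div F(s)\,ds$. The energy estimate in $X$ gives
\begin{equation}\label{vX}
\n{v}_{L^\infty X}+\n{\nabla v}_{L^2X}\le C\delta.
\end{equation}
Let $\Delta_j$ be the Littlewood--Paley blocks. Put $\alpha_j=2^{3j/2}\jb{j}^{1/2}$ for $j\le0$ and $\alpha_j=2^{j/2}$ for $j>0$. We claim that for some $c_0>0$,
\begin{equation}\label{Str}
\int_0^\infty e^{c_04^jt}\n{T(t)\Delta_jh}_\infty^2\,dt\le C\alpha_j^2\n{\Delta_jh}_2^2.
\end{equation}
Indeed, $\n{T(t)\Delta_jh}_\infty\le Ce^{-c_04^jt}\n{W(t)\Delta_jh}_\infty$. For $j>0$, Bernstein's inequality finishes the proof of the claim.

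For $j\le0$ we use the dispersive estimate of \cite{KLT} (see also \cite[Proposition 3.3]{FLX}): localized to frequency $2^j$, the operator $W(t)$ maps $L^1$ to $L^\infty$ with norm at most $C2^{3j}\jb{t}^{-1}$. On any interval $\mathcal I$ of length $4^{-j}$, the $TT^*$ argument and Schur's test give
\[
\n{W(t)\Delta_jh}_{L^2(\mathcal I;L^\infty)}^2\le C2^{3j}\log(2+4^{-j})\n{\Delta_jh}_2^2.
\]
Summing over consecutive intervals proves \eqref{Str}.

By the Cauchy--Schwarz inequality,
\[
\Big\|\int_0^tT(t-s)\Delta_j\div F\,ds\Big\|_\infty^2\le C4^{-j}\int_0^te^{c_04^j(t-s)}\n{T(t-s)\Delta_j\div F(s)}_\infty^2ds.
\]
Integrating in $t$ and using \eqref{Str}, we get
\[
\n{\Delta_jv}_{L^2L^\infty}\le C\alpha_j\big(\n{\Delta_ju_0}_2+\n{\Delta_jF}_{L^2L^2}\big)\le\frac{C\alpha_j\delta}{\min\{2^j,2^{\sigma j}\}}.
\]
This is summable over $j\in\mathbb Z$ because $\sigma<\frac32$. As $\PP$ is bounded on each block, we conclude that
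\begin{equation}\label{vinf}
\n{v}_{L^2L^\infty}+\n{\PP(e_3\times v)}_{L^2L^\infty}\le C\delta.
\end{equation}
Now $\partial_tv=\Delta v-\Om\PP(e_3\times v)+\PP\div F$. Together with \eqref{emb}, \eqref{vX} and \eqref{vinf}, this gives
\begin{equation}\label{vloc}
\n{v}_{L^2H^2(B_R)}+\n{\partial_tv}_{L^2L^2(B_R)}\le C\delta.
\end{equation}

\smallskip\noindent{\it Step 2. The correction.}
The field $w=u-Jv$ solves
\[
\partial_tw+Lw=\PO h,\qquad h=\Pi\partial_tv+\LL\Pi v,\qquad w(0)=\Pi u_0.
\]
By \eqref{emb} and \eqref{vloc}, $\n{w(0)}_{H^1}+\n{h}_{L^2L^2}\le C\delta$. Since $h$ is supported in $\overline{B_R}$, we have $|(h,w)|\le C\n{h}_2\n{\nabla w}_2$. The energy estimate therefore gives
\begin{equation}\label{wen}
\n{w}_{L^\infty L^2}+\n{\nabla w}_{L^2L^2}\le C\delta.
\end{equation}
Next we test the equation with $Aw$. To estimate the Coriolis term, put $z=\PP(e_3\times w)$. Then $\n{\nabla z}_2+\n{z}_{H^1(B_R)}\le C\n{\nabla w}_2$ and $Jz\in V$. Hence
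\[
|(e_3\times w,Aw)|=|(\nabla Jz,\nabla w)+(\Pi z,Aw)|\le C\n{\nabla w}_2\big(\n{\nabla w}_2+\n{Aw}_2\big).
\]
It follows that
\[
\frac d{dt}\n{\nabla w}_2^2+\n{Aw}_2^2\le C\big(\n{h}_2^2+\n{\nabla w}_2^2\big).
\]
By \eqref{wen} and \eqref{Hey}, $\n{w}_{L^\infty H^1}+\n{\nabla w}_{L^2H^1(\OO)}\le C\delta$.

Finally, $\n{w}_\infty\le C\n{\nabla w}_{H^1(\OO)}$ and $\n{w}_X\le C\n{\nabla w}_2$. Also $\n{\Pi v}_\infty\le C\n{v}_\infty$ and, by \eqref{emb}, $\n{\Pi v}_X\le C\n{v}_X$. Since $u=v-\Pi v+w$, the proof is complete.
\end{proof}

\subsection{Sharpness of decay rates}
\begin{prop}\label{low}
Let $M\in C^1(\R;\mathbb C^3)$, and define $\UU$ as in Theorem \ref{T3}.
\begin{enumerate}
\item If $M\not\equiv0$ on $(-|\Om|,|\Om|)$, then $\n{\UU(t)}_p\ge cr_p(t)$ for $2\le p<4$ and large $t$.
\item If $M(0)\in\R^3\setminus\{0\}$, then the same bound holds for $4\le p<\infty$.
\end{enumerate}
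\end{prop}
\begin{proof}
Write $\UU(t,x)=t^{-3/2}Z(t,t^{-1/2}x)$. We must show that $\n{Z(t)}_p\ge c\DD_p(t)$. By orthogonality,
\[
|\widehat Z(t,\xi)|^2=e^{-2|\xi|^2}\sum_\pm|Q_\pm(\xi)M(\pm\Om\Psi(\xi))|^2,
\]
which is independent of $t$.

Suppose that a function $z$ satisfies $\n{x_iz}_2\le\ell_i\n{z}_2$ for $i=1,2,3$. Then the box $\{|x_i|\le2\ell_i\}$ carries at least a quarter of $\n{z}_2^2$. H\"older's inequality gives
\begin{equation}\label{box}
\n{z}_p\ge c(\ell_1\ell_2\ell_3)^{-(\frac12-\frac1p)}\n{z}_2.
\end{equation}

(1) For $|\lambda|<1$, the average of $Q_+$ over the circle $\{|\xi|=1,\ \xi_3=\lambda\}$ is
\[
\frac14\operatorname{diag}\big(1+\lambda^2,\,1+\lambda^2,\,2-2\lambda^2\big)+\frac{i\lambda}2\,e_3\times.
\]
Its eigenvalues are $(1\pm\lambda)^2/4$ and $(1-\lambda^2)/2$, and they are positive. Hence $\widehat Z\not\equiv0$.

Choose $\zeta\in C_c^\infty(\R^3\setminus\{0\})$ such that $z=\zeta(D)Z$ is non-zero. Its $L^2$ norm does not depend on $t$, and $\n{\nabla\widehat z}_2\le Ct$. By \eqref{box},
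\[
\n{Z}_p\ge c\n{z}_p\ge ct^{-3(\frac12-\frac1p)}\ge c\DD_p(t).
\]

(2) Fix a non-zero $\zeta\in C_c^\infty((\frac12,2))$. For dyadic $\theta\in[t^{-1},\theta_0]$, put
\[
z_\theta=\zeta(|D_{\rm h}|)\,\zeta(|D_3|/\theta)Z,\qquad D_{\rm h}=(D_1,D_2).
\]
On $\{\xi_3=0\}$ we have $|\widehat Z|=e^{-|\xi|^2}|\xi\times M(0)|/|\xi|$, which is non-zero almost everywhere on that plane. Hence $\n{z_\theta}_2^2\simeq\theta$ if $\theta_0$ is small.

On the support of $\widehat z_\theta$ we have $|\nabla_{\rm h}\Psi|\le C\theta$. Therefore $|\nabla_{\rm h}\widehat z_\theta|\le Ct\theta$ and $|\partial_3\widehat z_\theta|\le Ct$. By \eqref{box},
\[
\n{z_\theta}_p\ge c\,\theta^{\frac12}(\theta^2t^3)^{-(\frac12-\frac1p)}.
\]
The maps $Z\mapsto z_\theta$ are uniformly bounded on $L^p$. For $p>4$, the choice $\theta\simeq t^{-1}$ gives $\n{Z}_p\ge ct^{-1+1/p}$.

For $p=4$, each $\theta$ gives $\n{z_\theta}_4^4\ge ct^{-3}$. The map $Z\mapsto(z_\theta)_\theta$ is bounded from $L^2$ to $\ell^2L^2$ and from $L^\infty$ to $\ell^\infty L^\infty$. By interpolation,
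\[
\n{Z}_4^4\ge c\sum_\theta\n{z_\theta}_4^4\ge ct^{-3}\log t.\qedhere
\]
\end{proof}

\section{Nonlinear analysis}\label{sec:non}
\begin{proof}[Proof of Theorem \ref{T2}]
We first check that
\begin{equation}\label{prod}
\n{u\otimes u}_X\le C\n{u}_\infty\n{u}_X.
\end{equation}
Split $u=u_{\rm l}+u_{\rm h}$ by a smooth cut-off at frequency $1$. Then
\[
\n{u_{\rm l}}_{\dot H^\sigma}+\n{u_{\rm h}}_{H^1}\le C\n{u}_X,\qquad\n{u_{\rm l}}_{W^{1,\infty}}+\n{u_{\rm h}}_\infty\le C\n{u}_\infty.
\]
The usual product estimate in $\dot H^\sigma\cap L^\infty$ bounds $u_{\rm l}\otimes u_{\rm l}$ in $\dot H^\sigma$. The Leibniz rule bounds the other three products in $\dot H^1$. This proves \eqref{prod}.

For $t<T^*$ let $E(t)=\n{u}_{L^\infty(0,t;X)}+\n{u}_{L^2(0,t;L^\infty)}$. This function is finite and continuous, with $E(0+)=\n{u_0}_X$. Proposition \ref{ST} with $F=-u\otimes u$ and \eqref{prod} give, for some $C_0\ge1$,
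\[
E(t)\le C_0\big(\n{u_0}_X+E(t)^2\big).
\]
If $\varepsilon=1/(8C_0^2)$, continuity yields $E(t)\le2C_0\n{u_0}_X$ on $(0,T^*)$. Since $\n{u}_{H^1}\le C(\n{u_0}_2+\n{u}_X)$, we conclude that $T^*=\infty$.

Now let $u$ be a Leray solution. By \eqref{SEI} there is a good time $t_0\le C\n{u_0}_2^2$ with $\n{u(t_0)}_{X^1}\le\varepsilon$. After $t_0$, the solution agrees with a global strong solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $g=-(u\cdot\nabla)u$. Testing the equation with $S'(t-s)\phi$, where $\phi\in D(A)$, gives Duhamel's formula in the weak sense:
\begin{equation}\label{Duh}
u(t)=S(t)u_0+\int_0^tS(t-s)\PO g(s)\,ds.
\end{equation}

\smallskip\noindent{\it Step 1. Energy decay.}
We average in time, as in \cite{BM}. Let $G(t)=\int_0^t\n{u}_2\n{\nabla u}_2\,ds$, so that $\int_0^t\n{g}_1ds\le G(t)$. By \eqref{SEI}, \eqref{Duh} and \eqref{heat},
\[
\n{u(t)}_2\le\frac1t\int_0^t\n{u(s)}_2\,ds\le Ct^{-\frac34}\big(\n{u_0}_1+G(t)\big).
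\]
Also, by \eqref{SEI},
\[
G(t)\le t^{\frac12}\n{u_0}_2^2,\qquad G(2t)-G(t)\le Ct^{\frac12}\sup_{s\ge t/2}\n{u(s)}_2^2.
\]
Using these inequalities in turn, we obtain $\n{u(t)}_2=O(t^{-1/4})$, then $G(t)=O(\log t)$, and then $\n{u(t)}_2=O(t^{-3/4}\log t)$. Summing over dyadic intervals, we find that $G(\infty)<\infty$. Hence $\n{u(t)}_2=O(t^{-3/4})$. The same steps show that
\begin{equation}\label{quad}
G(\infty)\le C\big(\n{u_0}_1+\n{u_0}_2\big)^2\quad\text{if }\n{u_0}_1+\n{u_0}_2\le1.
\end{equation}

\smallskip\noindent{\it Step 2. The $L^p$ estimates.}
For large $t$, Step 1 and \eqref{SEI} provide a good time $t_0\in[t/2,t]$ with $\n{\nabla u(t_0)}_2\le Ct^{-5/4}$. Theorem \ref{T2} with $\sigma=1$ then gives $\n{\nabla u(t)}_2\le Ct^{-5/4}$.

Split the integral in \eqref{Duh} at $t/2$. Use Theorem \ref{T1} on the first half. On the second half use \eqref{heat} and $\n{g}_2\le\n{u}_\infty\n{\nabla u}_2$. This gives
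\begin{equation}\label{late}
\n{u(t)}_p\le Cr_p(t)+Ct^{-\frac14-\frac32(\frac12-\frac1p)}\sup_{t/2\le s\le t}\n{u(s)}_\infty.
\end{equation}
For $p=\infty$ the coefficient of the supremum is $Ct^{-1}$. Since $\n{u(t)}_\infty$ is locally bounded for large $t$, we can absorb this term and obtain $\n{u(t)}_\infty\le Ct^{-5/2}$. The last term of \eqref{late} is then $O(t^{-11/4})$ for every $p$. This proves \eqref{up}; for $L^{4,\infty}$ use \eqref{linw} on the first half. In particular,
\begin{equation}\label{uloc}
\n{u(s)}_{L^2(\OO_R)}\le C\jb{s}^{-\frac52}\quad(s\ge0),\qquad\n{g(s)}_2\le Cs^{-\frac{15}4}\quad(s\text{ large}).
\end{equation}

\smallskip\noindent{\it Step 3. The impulse.}
Let $a,b,c$ be as in Lemma \ref{rep}, and put $d=c+J^*g$. For $h\in Y:=L^1+Y^2$, write $\int h$ for its total integral. Set $\beta=\int b$ and $\gamma=\int d$. A solenoidal $L^1$ field has mean zero, so $\int u_0=0$; also $\int g=0$. Taking $\Lambda_j=\Pi e_j$, we therefore have $\int a=-\beta(0)$ and
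\[
\beta_j=(u,\Lambda_j),\qquad\gamma_j=(u,\LL'\Lambda_j)-(u\otimes u,\nabla\Lambda_j).
\]
Comparison with \eqref{imp} gives $I(t)=\beta(t)-\beta(0)+\int_0^t\gamma\,ds$.

By \eqref{uloc}, $|\beta(s)|+|\gamma(s)|\le C\jb{s}^{-5/2}$. Hence $I_\infty$ exists, $I-I_\infty=O(t^{-3/2})$, and
\begin{equation}\label{Mf}
M(\lambda)=-\beta(0)+\int_0^\infty e^{-i\lambda s}\big(i\lambda\beta(s)+\gamma(s)\big)ds.
\end{equation}
This function is $C^1$. Writing $\Gamma_k=\partial_\tau^k\Gamma$ and taking Fourier transforms, we see that
\begin{equation}\label{Uf}
\UU(t)=-\Gamma_0(t,t)\beta(0)+\int_0^\infty\big[\Gamma_1(t,t-s)\beta(s)+\Gamma_0(t,t-s)\gamma(s)\big]ds.
\end{equation}

\smallskip\noindent{\it Step 4. The profile.}
Let $p<\infty$, so that $t^{-5/2}=o(r_p(t))$. By \eqref{Uf} and Lemma \ref{ker}, $\n{\UU(t)}_\infty\le Ct^{-5/2}$. The same bound holds for $u$. Hence the ball $B_{R+1}$ contributes $o(r_p(t))$ to \eqref{prof}.

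On $\{|x|>R+1\}$ we compare \eqref{repf} with \eqref{Uf}. In \eqref{repf}, consider the term $\PP b(t)$ and the integral over $s\ge t/2$. We use \eqref{off2}, \eqref{bc} and \eqref{uloc} for $b$ and $c$, and the $L^2$--$L^p$ bound of $T$ for $J^*g$. The $L^p$ norm of these terms is at most
\[
Ct^{-\frac52}\Big(1+\int_0^tr_p(1+\tau)\,d\tau\Big)+Ct^{-\frac{11}4}=o(r_p(t)).
\]
Indeed, either the integral is bounded, or it is $O(t^{1/4})$ and $r_p(t)\ge ct^{-1}$. In \eqref{Uf}, the integral over $s\ge t/2$ has norm $O(t^{-\frac32(1-\frac1p)-\frac32})$. This is $o(r_p(t))$ because $\DD_p(t)\ge\jb{t}^{-1}$.

It remains to compare the terms with $0\le s\le t/2$. For $k=0,1$ and $h\in Y$, put
\[
\mathcal E_k(t,s,h)=r_p(t)^{-1}\Big\|(\partial_t^kT)(t-s)h-\Gamma_k(t,t-s)\int h\Big\|_p.
\]
By Lemmas \ref{ker} and \ref{off}, $\mathcal E_k\le C\n{h}_Y$ for $t\ge2$. We claim that $\mathcal E_k\to0$ as $t\to\infty$ for fixed $s$ and $h$.

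By density we may assume that $h$ has compact support. By Taylor's formula and Lemma \ref{ker}, replacing $h$ by $\delta_0\int h$ changes $\mathcal E_k$ by $O(t^{-1/2})$. Replacing $e^{(t-s)\Delta}$ by $e^{t\Delta}$ changes it by $O(s/t)$. The term $\Delta T$ in $\dot T$ contributes $O(1/t)$. After these changes the difference is zero, which proves the claim.

Finally, $a\in Y$, and $\int_0^\infty(\n{b}_Y+\n{d}_Y)\,ds<\infty$ by \eqref{bc}, \eqref{uloc} and $G(\infty)<\infty$. Dominated convergence now yields \eqref{prof}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
(1) If $I\equiv0$, then $\UU=0$ and \eqref{prof} gives the assertion.

Let $I\not\equiv0$. By \eqref{Mf}, $M$ extends continuously to $\{\operatorname{Im}\lambda\le0\}$ and is holomorphic in the interior. If $M$ vanished on $(-|\Om|,|\Om|)$, it would vanish identically by the reflection principle. Then $I_\infty=M(0)=0$, and the Fourier transform of $I\mathbf 1_{t>0}$ would vanish. This is a contradiction.

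Thus Proposition \ref{low}(1) and \eqref{prof} give the lower bound for $2\le p<4$. The bound in $L^{4,\infty}$ follows from the case $p=3$, the upper bound in $L^2$, and the inequality $\n{u}_3\le C\n{u}_2^{1/3}\n{u}_{L^{4,\infty}}^{2/3}$.

(2) For a short time $u$ is the strong solution, and $\partial_tu(0)=-\PO k_0$ with $k_0=\LL u_0+(u_0\cdot\nabla)u_0$. On $\OO$ we have $\Lambda_j-\PO\Lambda_j=\nabla\phi_j$. Differentiating \eqref{imp} at $t=0$ therefore gives
\[
\frac{dI_j}{dt}(0)=(k_0-\PO k_0,\Lambda_j)=(k_0,\nabla\phi_j).
\]
Since $\Delta u_0\in H$, this is the integral in \eqref{crit}. Hence \eqref{crit} implies $I\not\equiv0$.

That integral is a continuous polynomial in $u_0$. To prove genericity it suffices to show that its linear part is non-zero. Otherwise $e_3\times\nabla\phi_j$ would be orthogonal to $C^\infty_{c,\rm sol}(\OO)$. Its curl, which equals $-\partial_3\nabla\phi_j$, would then vanish. As $\nabla\phi_j\in L^2$, this forces $\nabla\phi_j=0$ for $x_3>R$, and hence on $\OO$ by analyticity. This contradicts $\partial_n\phi_j=n_j$.

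(3) If $I_\infty=M(0)\ne0$, then Proposition \ref{low} and \eqref{prof} give the lower bound for $p<\infty$. The case $p=\infty$ follows from $\n{u}_{10}\le\n{u}_5^{1/2}\n{u}_\infty^{1/2}$, because $r_{10}=r_5^{1/2}r_\infty^{1/2}$.

To produce data with $I_\infty\neq0$, define on $\OO$
\[
h=\int_0^\infty S'(t)\PO\LL'\Lambda_1\,dt-\Lambda_1.
\]
By Theorem \ref{T1} and \eqref{heat}, the integral converges in $L^3\cap L^\infty$. Thus $h$ is solenoidal, belongs to $L^3\cap L^\infty$, is continuous up to the boundary, and equals $-e_1$ on $\partial\OO$.

By Step 3 above,
\[
I_\infty\cdot e_1=-(u_0,\Lambda_1)+\int_0^\infty\big[(u,\LL'\Lambda_1)-(g,\Lambda_1)\big]dt.
\]
Inserting \eqref{Duh} and using Fubini's theorem, we obtain
\begin{equation}\label{Iinf}
I_\infty\cdot e_1=(u_0,h)+\int_0^\infty(g,h)\,dt.
\end{equation}

We claim that $(U,h)\ne0$ for some $U\in C^\infty_{c,\rm sol}(\OO)$. Otherwise $h$ is curl-free, hence harmonic, and it tends to zero at infinity because $h\in L^3$. By the maximum principle, $h=-\psi e_1$, where $\psi$ is harmonic, equals $1$ on $\partial\OO$ and tends to $0$ at infinity. The condition $\div h=0$ then reads $\partial_1\psi=0$. This is impossible along the ray in the direction $e_1$ issued from a point of $K$ that maximizes $x_1$. The claim follows.

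For $u_0=\alpha U$, formulas \eqref{Iinf} and \eqref{quad} give $I_\infty\cdot e_1=\alpha(U,h)+O(\alpha^2)$. This is non-zero for all small $\alpha\neq0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BMN} A. Babin, A. Mahalov and B. Nicolaenko, \emph{Global regularity of 3D rotating Navier--Stokes equations for resonant domains}, Indiana Univ. Math. J. 48 (1999).
\bibitem{BM} W. Borchers and T. Miyakawa, \emph{Algebraic $L^2$ decay for Navier--Stokes flows in exterior domains}, Acta Math. 165 (1990).
\bibitem{CDGG} J.-Y. Chemin, B. Desjardins, I. Gallagher and E. Grenier, \emph{Mathematical Geophysics}, Oxford University Press, 2006.
\bibitem{ET} T. Egashira and R. Takada, \emph{Large time behavior of solutions to the 3D rotating Navier--Stokes equations}, J. Math. Fluid Mech. 25 (2023).
\bibitem{FLX} M. Fujii, Y. Li and J. Xu, \emph{Sharp decay estimates for global solutions to the incompressible rotating Navier--Stokes equations}, arXiv:2607.05237.
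\bibitem{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.
\bibitem{GM} M. Giaquinta and G. Modica, \emph{Non linear systems of the type of the stationary Navier--Stokes system}, J. Reine Angew. Math. 330 (1982).
\bibitem{HM} C. He and T. Miyakawa, \emph{On $L^1$-summability and asymptotic profiles for smooth solutions to Navier--Stokes equations in a 3D exterior domain}, Math. Z. 245 (2003).
\bibitem{He} J. G. Heywood, \emph{The Navier--Stokes equations: on the existence, regularity and decay of solutions}, Indiana Univ. Math. J. 29 (1980).
\bibitem{HS} M. Hieber and Y. Shibata, \emph{The Fujita--Kato approach to the Navier--Stokes equations in the rotational framework}, Math. Z. 265 (2010).
\bibitem{HiS} T. Hishida and Y. Shibata, \emph{$L_p$--$L_q$ estimate of the Stokes operator and Navier--Stokes flows in the exterior of a rotating obstacle}, Arch. Ration. Mech. Anal. 193 (2009).
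\bibitem{IT} T. Iwabuchi and R. Takada, \emph{Global solutions for the Navier--Stokes equations in the rotational framework}, Math. Ann. 357 (2013).
\bibitem{Iw} H. Iwashita, \emph{$L_q$--$L_r$ estimates for solutions of the nonstationary Stokes equations in an exterior domain and the Navier--Stokes initial value problems in $L_q$ spaces}, Math. Ann. 285 (1989).
\bibitem{Kim} J. Kim, \emph{Rotational effect on the asymptotic stability of the MHD system}, J. Differential Equations 319 (2022).
\bibitem{KLT} Y. Koh, S. Lee and R. Takada, \emph{Dispersive estimates for the Navier--Stokes equations in the rotational framework}, Adv. Differential Equations 19 (2014).
\bibitem{Ko} H. Kozono, \emph{Rapid time-decay and net force to the obstacles by the Stokes flow in exterior domains}, Math. Ann. 320 (2001).
\bibitem{MS} T. Miyakawa and H. Sohr, \emph{On energy inequality, smoothness and large time behavior in $L^2$ for weak solutions of the Navier--Stokes equations in exterior domains}, Math. Z. 199 (1988).
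\bibitem{SS} H. F. Smith and C. D. Sogge, \emph{Global Strichartz estimates for nontrapping perturbations of the Laplacian}, Comm. Partial Differential Equations 25 (2000).
\bibitem{So} H. Sohr, \emph{The Navier--Stokes Equations: An Elementary Functional Analytic Approach}, Birkh\"auser, 2001.
\bibitem{Vo} G. Vodev, \emph{Semi-classical resolvent estimates and regions free of resonances}, Math. Nachr. 287 (2014).
\bibitem{Yo} T. Yoshizawa, \emph{Temporal decay estimates for global solutions of the Navier--Stokes equations with the Coriolis force}, arXiv:2604.21217.
\end{thebibliography}
\end{document}
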